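\documentclass[reqno]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}

\title[Undecidability for essential tangle decompositions]{The existence of a balanced essential tangle decomposition of a hyperbolic link is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no algorithm decides whether a hyperbolic link in the 3-sphere has an essential tangle decomposition whose sphere meets all the components of the link in the same number of points. Consequently, the least number of strings of such a decomposition is not bounded by any computable function of the crossing number. The proof encodes Diophantine equations in infinite families of meridional essential planar surfaces.
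\end{abstract}

\maketitle

\section{Introduction}

Much of the algorithmic theory of 3-manifolds rests on the ability to find essential surfaces. Following Haken, Jaco and Oertel \cite{JO} showed how to decide whether a closed irreducible 3-manifold contains one. Jaco, Rubinstein and Sedgwick \cite{JRS} showed how to decide whether a link exterior contains an essential planar surface. In a hyperbolic link exterior one can even list all the essential surfaces of a given Euler characteristic \cite[Theorem 6.12]{La}. For closed surfaces, under mild hypotheses, Dunfield, Garoufalidis and Rubinstein \cite{DGR} proved that the count by Euler characteristic, with disconnected surfaces included, is eventually quasi-polynomial.

\medskip\noindent
Bounding only the genus is a different matter. Oertel \cite{Oe} proved that finiteness still holds in the absence of essential surfaces of genus at most one. However, Nogueira \cite{No} constructed hyperbolic knots each having essential tangle decompositions with any number $n\geq 2$ of strings. So the meridional essential planar surfaces of one hyperbolic exterior can form an infinite family, and it is natural to ask whether such families can be described effectively. In this paper we show that, for links, a very simple question about them has no algorithmic answer.

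\medskip\noindent
A sphere meeting a link $L\subset S^3$ transversely defines an \textit{essential tangle decomposition} if its intersection with the exterior of $L$ is incompressible and not boundary parallel. We call the decomposition \textit{balanced} if the sphere meets all the components of $L$ in the same positive number of points.

\begin{thm}\label{main}
\begin{itemize}
\item[(a)] There is no algorithm which, given a diagram of a hyperbolic link in the 3-sphere, decides whether the link has a balanced essential tangle decomposition.
\item[(b)] For every computable function $f$ there is a hyperbolic link, with a diagram of $c$ crossings, that has balanced essential tangle decompositions but none with at most $f(c)$ strings.
\end{itemize}
\end{thm}

\noindent
The link is the only input, and the property depends only on its isotopy class. The problem is decidable for each fixed number of strings, so the theorem depends on infinite families like those of \cite{No}. Our links have many components, and we do not know whether the problem is decidable for links with two.

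\medskip\noindent
We reduce from Hilbert's tenth problem \cite{Ma}, using several ideas from earlier work. The description of the connectivity of a surface by pairings of intervals is that of Agol, Hass and Thurston \cite{AHT}. The recursion in Lemma \ref{lem:pal} is a palindromic form of the Arnoux--Rauzy algorithm \cite{AR}, related to the three-period Fine--Wilf theorem \cite{CMR}. Obtaining multiplication from divisibility and algebraic units goes back to Lipshitz \cite{Li}. The results closest to our Proposition \ref{prop:folds} are the recent proofs that word equations with length constraints are undecidable \cite{W1,W2}. We need a different statement, in which the pairings are reflections and must form a tree, and we prove it directly. Finally, we exclude unwanted surfaces by adapting Agol's construction of small braids \cite{Ag}.

\medskip\noindent
The paper is organized as follows. In Section \ref{sec:folds} we encode Diophantine equations in systems of reflections of an interval. In Section \ref{sec:links} we build hyperbolic links from these systems. In Section \ref{sec:surfaces} we study their balanced decompositions and prove Theorem \ref{main}. The Appendix contains the adaptation of Agol's argument. All manifolds are orientable, submanifolds are in general position, and $N(X)$ denotes a regular neighborhood of $X$. Natural numbers include $0$.

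\section{Diophantine equations and systems of folds}\label{sec:folds}

A \textit{system of folds} consists of a natural number $\ell$ and pairs of integers $(c_i,r_i)$, $i=1,\ldots,k$, with $0\leq r_i\leq c_i\leq \ell-r_i$. Its \textit{graph} has vertices $1,\ldots,\ell$. The fold $(c,r)$, of \textit{center} $c$ and \textit{radius} $r$, contributes an edge from $c+1-j$ to $c+j$ for each $1\leq j\leq r$. Multiple edges are kept, so the graph is a forest if and only if it has exactly $\ell-\sum r_i$ components. A \textit{transversal} is a set containing exactly one vertex of each component.

For $y\geq1$, the folds $(p+y,y)$ and $(p+y-1,y-1)$ form a path through the vertices of the interval $(p,p+2y]$. We call this pair the \textit{chain} on that interval.

For $y\geq 1$ and $z\geq 0$, let $\Delta(y,z)$ be the graph on $8y+8z$ vertices given by the folds $(4y+4z,4y+4z)$, $(4z,4z)$ and $(2y,1)$, together with the chains on $(4z,4z+2y]$ and $(4z+2y,4z+4y]$.

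\begin{lem}\label{lem:div}
If $y$ divides $z$ then $\Delta(y,z)$ is a tree. Otherwise it is not a forest.
\end{lem}
\begin{proof}
The first two folds are restrictions of two reflections of $\mathbb Z$, which generate a group with fundamental domain $(4z,4z+4y]$. These folds connect each vertex to its representative in that domain. After adding the chains we have two components, and a count of edges shows that the graph is a forest. The vertices $v$ and $v+1$ lie in different components exactly when $v\equiv 4z+2y \pmod{4y}$. Hence the fold $(2y,1)$ joins the components if $y\mid z$, and creates a cycle otherwise.
\end{proof}

For $0\leq b_1,b_2,b_3\leq a$, let $\Pi(a;b_1,b_2,b_3)$ be the graph on $2a$ vertices given by the folds $(a,a)$ and $(b_i,b_i)$, $i=1,2,3$.

\begin{lem}\label{lem:pal}
Let $\Pi=\Pi(a;b_1,b_2,b_3)$, with $b_1\geq b_2,b_3$.
\begin{itemize}
\item[(i)] If $2b_1\geq a$, then $\Pi$ is a forest if and only if $\Pi(b_1;2b_1-a,b_2,b_3)$ is. A transversal of the latter is a transversal of $\Pi$.
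\item[(ii)] If $2b_1\leq a$, then $\Pi$ is a forest if and only if $\Pi(b_1;b_2,b_3,0)$ is. A transversal of the latter, together with $(2b_1,a]$, is a transversal of $\Pi$.
\item[(iii)] If $\Pi$ is a forest and $b_1>0$, then $b_1>b_2+b_3$.
\end{itemize}
\end{lem}
\begin{proof}
A labeling of the vertices that is constant on components is a palindrome $w$ of length $2a$ whose prefixes of lengths $2b_i$ are palindromes. Let $u$ be its prefix of length $2b_1$. Then $w$ also ends with $u$.

In (i) the two copies of $u$ cover $w$ and overlap in $4b_1-2a$ letters. So $u$ determines $w$, and a palindrome $u$ extends to a palindrome of length $2a$ exactly when its prefix of length $4b_1-2a$ is a palindrome. In (ii) we have $w=umu$, where $m$ is an arbitrary palindrome of length $2a-4b_1$. This gives the statements on transversals. In both cases, passing to the smaller graph changes the number of components by the same amount as the number of vertices minus edges, which gives the statements on forests.

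For (iii), the subgraph $\Pi(b_1;b_2,b_3,0)$ is a non-empty forest, so it has more vertices than edges.
\end{proof}

Let $\alpha$ be the real root of $X^3=X^2+X+1$ and let $\OO=\mathbb Z[\alpha]$. We write $\xi\mapsto\xi'$ for a non-real embedding of $\OO$ and $\Nm$ for the norm. Then $\Nm\alpha=1$ and $|\alpha'|=\alpha^{-1/2}$. For $\xi\in\OO$ and $j\in\mathbb Z$, the integers
\[
t_j=t_j(\xi)=\alpha^j\xi+2\,\mathrm{Re}\big((\alpha')^j\xi'\big)
\]
satisfy $t_{j+3}=t_{j+2}+t_{j+1}+t_j$. For an integer $x\geq1$ with $t_j,t_{j+1},t_{j+2}\geq x$, put
\[
\Pi_j(\xi,x)=\Pi(t_{j+3}-x;\ t_{j+2}-x,\ t_{j+1}-x,\ t_j-x).
\]
The recurrence gives
\begin{equation}\label{eq:rec}
2(t_{j+2}-x)-(t_{j+3}-x)=t_{j-1}-x .
\end{equation}
Hence Lemma \ref{lem:pal}(i) has the following consequence.

\smallskip\noindent
$(\ast)$ \textit{If $t_h,t_{h+1},t_{h+2}\geq x$ and $j\geq h$, then $\Pi_j(\xi,x)$ is a forest if and only if $\Pi_h(\xi,x)$ is, and a transversal of the latter is a transversal of the former.}
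\smallskip

Given $\theta_0=1,\theta_1,\ldots,\theta_m\in\OO$, let $\Phi(\xi,x)$ be the condition that, for every $i$, the graph $\Pi_0(\theta_i\xi,x)$ is defined and is a forest.

\begin{lem}\label{lem:norm}
There are $\theta_1,\ldots,\theta_m\in\OO$ and positive integers $c,C$ such that
\begin{itemize}
\item[(i)] $\Phi(\xi,x)$ implies $0<|\Nm\xi|\leq Cx^3$;
\item[(ii)] for all large $k$ and all integers $y\geq1$ the condition $\Phi(y\alpha^k,cy)$ holds, and each of its forests has a transversal that is a union of at most four intervals.
\end{itemize}
\end{lem}
\begin{proof}
Embed $\OO$ as a lattice in $\mathbb R\times\mathbb C$ by $\xi\mapsto(\xi,\xi')$. The functions $t_0,t_1,t_2$ extend to linear coordinates on this space. Where they are non-negative and not all zero, $t_j$ grows like $\alpha^j$, so the real coordinate is positive. By compactness, $z(\xi)=\xi'/\xi$ satisfies $|z|\leq\rho$ on this cone, for some constant $\rho$.

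Let $U\subset\mathbb C$ be the non-empty open set of values of $z$ at points where $t_0,t_1,t_2$ are positive and the largest is less than $3/2$ times the smallest. The numbers $z(\theta)$, for positive $\theta\in\OO$, are dense in $\mathbb C$. So we can choose positive $\theta_1,\ldots,\theta_m$ such that the sets $z(\theta_i)^{-1}U$ cover the annulus $\rho\alpha^{-3/2}\leq|z|\leq\rho$.

Suppose $\Phi(\xi,x)$ holds. As $\theta_0=1$, we have $\xi>0$ and $0<|z(\xi)|\leq\rho$. Division by $\alpha$ multiplies $|z|$ by $\alpha^{3/2}$. So there are $h\leq0$ and $i$ such that $\eta=\theta_i\alpha^h\xi$ has $z(\eta)\in U$. Let $\tau$ be the smallest of $t_0(\eta),t_1(\eta),t_2(\eta)$. If $\tau\geq 2x$, then $\Pi_h(\theta_i\xi,x)$ is a forest by $(\ast)$. But its largest $b_j$ is positive and less than $\frac32\tau-x\leq2(\tau-x)$, contradicting Lemma \ref{lem:pal}(iii). Therefore the three coordinates of $\eta$ lie in $(0,3x)$, and $|\Nm\xi|\leq|\Nm\eta|\leq Cx^3$.

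For (ii), choose $j_0$ such that every sequence $t_j(\theta_i)$ is positive and increasing for $j\geq j_0$, and choose $c$ larger than every $t_{j_0+2}(\theta_i)$. Fix $i$, and let $h>j_0+2$ be the first index with $t_h(\theta_i)\geq c$. For $\xi=y\theta_i$ and $x=cy$ we have $t_{h-3},t_{h-2},t_{h-1}<x\leq t_h$. By \eqref{eq:rec}, each of the first three parameters of $\Pi_h(\xi,x)$ is more than twice the next one. Applying Lemma \ref{lem:pal}(ii) three times, this graph is a forest with a transversal of the required form. By $(\ast)$, the same holds for $\Pi_k(\xi,x)=\Pi_0(\theta_i y\alpha^k,cy)$ whenever $k\geq h$.
\end{proof}

We fix these constants. Given natural numbers $y$ and $z$, consider the following conditions on a natural number $s$ and on $\epsilon,\omega\in\OO$ with natural coordinates in the basis $1,\alpha,\alpha^2$. Here $u=t_0(\epsilon)$ and $v=t_0(\omega)$.
\begin{itemize}
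\item[(S1)] $\Phi(\epsilon,c)$.
\item[(S2)] For $j=0,1,2,3$: $\Phi(\omega+j\epsilon,\,c(y+j))$, and $y+j$ divides each coordinate of $\omega+j\epsilon$.
\item[(S3)] $s\geq1$, $\ y\mid s$, $\ (y+1)\mid s$, $\ u-y>s+z$, $\ v\geq z$, and $(u-y)\mid(v-z)$.
\end{itemize}

\begin{lem}\label{lem:square}
There is $y_0\geq 1$ such that, for $y\geq y_0$, these conditions can be satisfied if and only if $z=y^2$. In that case we can take $\epsilon=\alpha^k$ and $\omega=y\alpha^k$ for any large $k$.
\end{lem}
\begin{proof}
If $z=y^2$, the stated values and $s=y(y+1)$ work by Lemma \ref{lem:norm}(ii).

Conversely, suppose the conditions hold, and let $\zeta=\omega/\epsilon$. All implied constants below are absolute. By Lemma \ref{lem:norm}(i), $d=|\Nm\epsilon|$ is a bounded positive integer, and the monic cubic $\Nm(\zeta+X)$ is $O(y^3)$ at $X=0,1,2$. So its coefficients, and hence the conjugates of $\zeta$, are $O(y^3)$. As $d/\epsilon\in\OO$, condition (S2) gives
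\[
d(\zeta-y)=\frac d\epsilon(\omega+j\epsilon)-d(y+j)\in(y+j)\OO\qquad(j=0,1,2,3).
\]
The least common multiple of $y,\ldots,y+3$ is at least $y^4/6$. So $d(\zeta-y)$ is zero or has a conjugate of modulus at least $y^4/6$. For large $y$ we conclude that $\omega=y\epsilon$. Then $v=yu$, and $z\equiv v\equiv y^2 \pmod{u-y}$. Since $s>y^2$, we have $|z-y^2|<u-y$, and so $z=y^2$.
\end{proof}

A \textit{fold problem} consists of a number $k$ and finitely many linear equations with integer coefficients, not necessarily homogeneous, in $\ell,c_1,r_1,\ldots,c_k,r_k$. A \textit{tree solution} is a system of folds that satisfies the equations and whose graph is a tree.

\begin{prop}\label{prop:folds}
From a Diophantine equation one can compute a fold problem that has a tree solution if and only if the equation has a solution in natural numbers.
\end{prop}
\begin{proof}
Using $2xy=(x+y)^2-x^2-y^2$ and shifting variables, rewrite the equation as a system of linear equations and conditions $z=y^2$ with $y\geq y_0$. By Lemmas \ref{lem:div} and \ref{lem:square}, with slack variables for the inequalities, its solvability is equivalent to that of a system of linear equations in natural unknowns together with finitely many conditions of the form ``this graph is a forest''. Each graph is given by a system of folds whose parameters are integral affine functions of the unknowns.

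Place these systems on consecutive intervals. For each unknown add a further interval of that length, with no edges, whose ends are the centers of two folds of radius zero. The unknowns are then differences of centers, so all the linear conditions become equations in $\ell,c_i,r_i$. If the Diophantine equation is solvable, then Lemmas \ref{lem:div}, \ref{lem:norm} and \ref{lem:square} give a solution for which the whole graph is a forest with a transversal made of at most $b$ intervals, where $b$ is computable. To finish the definition of the fold problem, add $4b$ folds subject to no equations.

A tree solution solves the Diophantine equation, since subgraphs of a tree are forests. Conversely, start with the forest just described. Put a chain on each interval of its transversal, omitting one vertex if the length is odd. This uses at most $2b$ folds and leaves a forest with at most $2b$ components. While the forest is disconnected, some two consecutive vertices lie in different components, and a fold of radius one joins them. Give any unused folds radius zero.
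\end{proof}

\section{A collection of hyperbolic links}\label{sec:links}

A \textit{book} is a connected 3-manifold $Y$ built from products $\Sigma\times I$ and \textit{bindings}. Each $\Sigma$ is a compact connected surface with non-empty boundary and $\chi(\Sigma)<0$. Each binding is a solid torus or a copy of $T^2\times[0,1]$. The annuli $\partial\Sigma\times I$ are glued to disjoint annuli on the bindings, which are longitudinal in the first case and essential in $T^2\times\{0\}$ in the second. Each binding receives at least two \textit{gluing annuli}.

We call the tori $T^2\times\{1\}$ the \textit{cusps}, and the rest of $\partial Y$ the \textit{free boundary}. The free boundary meets the bindings $T^2\times[0,1]$ in annuli, and we denote the union of their cores by $\gamma$.

A surface in $Y$ is \textit{standard} if it is a union of \textit{sheets} $\Sigma\times\{t\}$ and of annuli in the bindings, where each annulus joins a sheet to a sheet or to a cusp, and none is parallel into a gluing annulus. A \textit{tube} is such an annulus that lies in a binding $T^2\times[0,1]$ and has both ends on sheets.

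\begin{lem}\label{lem:book}
A book $Y$ is irreducible, and the following hold.
\begin{itemize}
\item[(i)] The free boundary and all standard surfaces without tubes are incompressible.
\item[(ii)] Let $F$ be a connected incompressible surface, not parallel into a cusp, whose boundary (if any) lies on the cusps with the slope of the gluing annuli. Then $F$ is isotopic to a standard surface.
\item[(iii)] Every incompressible torus is parallel to a cusp. An incompressible annulus with boundary in the free boundary is boundary parallel, or its boundary can be isotoped off $\gamma$.
\end{itemize}
\end{lem}
\begin{proof}
The pieces of $Y$ are irreducible and the union $\mathcal A$ of the gluing annuli is incompressible, so $Y$ is irreducible.

(i) Let $F$ be a standard surface without tubes or a parallel copy of the free boundary. No sheet or annulus of $F$ has two boundary circles in the same gluing annulus. Take a compressing disk meeting $\mathcal A$ minimally. It meets $\mathcal A$, because the pieces of $F$ are incompressible. By the usual innermost and outermost arguments, the intersection consists of arcs joining distinct circles of $F\cap\mathcal A$. The ends of an arc outermost in the disk lie on a single piece of $F$, a contradiction.

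(ii) Minimize the number of circles of $F\cap\mathcal A$. They are cores of $\mathcal A$, the pieces of $F$ are incompressible, and no piece is parallel into $\mathcal A$. So the pieces in the products are horizontal \cite{Wa}, and those in the bindings are annuli.

(iii) The first statement follows from (ii), as standard surfaces have negative Euler characteristic. For the second, let $A$ be incompressible and not boundary parallel, and hence boundary incompressible. The curves of $\gamma$ are joined to the cusps by disjoint annuli. An arc of intersection of $A$ with one of these annuli has both ends on $\gamma$, so it cuts off a disk from that annulus. An outermost such arc can be removed by an isotopy, and so $\partial A$ can be isotoped off $\gamma$.
\end{proof}

We will close up books with the handlebodies of the next proposition, proved in the Appendix. Let $\PP$ be a pants decomposition of the boundary of a handlebody $Z$. A \textit{$\PP$-surface} is a connected incompressible surface $F$, properly embedded in $Z$, whose boundary is non-empty and consists of curves parallel to curves of $\PP$. An \textit{accidental annulus} for $F$ is an embedded annulus, with interior disjoint from $F$, that joins an essential non-peripheral curve of $F$ to a curve of $\partial Z-\partial F$ parallel to one of $\PP$.

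\begin{prop}\label{prop:small}
For every $g\geq5$ there are a genus $g$ Heegaard splitting $S^3=Z\cup Z^*$ and a pants decomposition $\PP$ of $\partial Z$ by meridians of $Z^*$ such that the pants are incompressible in $Z$, and every $\PP$-surface is boundary parallel or has an accidental annulus.
\end{prop}

\begin{lem}\label{lem:hyp}
Glue a pair $(Z,\PP)$ as in Proposition \ref{prop:small} to each free boundary component of a book $Y$, so that no curve of $\PP$ can be isotoped off $\gamma$. Then the exterior $W$ of all the curves $\PP$ in the resulting manifold is hyperbolic.
\end{lem}
\begin{proof}
The manifold $W$ is a union of irreducible pieces along incompressible pants, so it is irreducible. Let $T$ be an incompressible torus meeting the pants minimally. If it misses them, it lies in $Y$ and is parallel to a cusp. Otherwise they cut $T$ into incompressible annuli whose boundary curves are parallel to curves of $\PP$. By Lemma \ref{lem:book}(iii) and Proposition \ref{prop:small}, each annulus is boundary parallel in its piece. By minimality it is parallel across a curve of $\PP$, and this is the same curve for adjacent annuli. So $T$ is peripheral. An atoroidal manifold with more than three boundary tori is not Seifert fibered, so $W$ is hyperbolic by Thurston's theorem \cite{Th}.
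\end{proof}

\begin{lem}\label{lem:hatcher}
Let $W$ be hyperbolic, with boundary a union of tori. Choose homology bases $\mu_i,\lambda_i$ on some of them, $T_1,\ldots,T_r$, and fix a slope on each of the others. Let $W(k)$ be the filling along the slopes $\mu_i+k_i\lambda_i$. There is a non-zero polynomial $p$ such that, if $p(k_1,\ldots,k_r)\neq0$ and $W(k)$ is irreducible, then every essential surface in $W(k)$ with the fixed boundary slopes is isotopic into $W$.
\end{lem}
\begin{proof}
Hatcher \cite{Ha} shows that there are finitely many subspaces of $H_1(\partial W;\mathbb R)$, isotropic for the intersection form, with the following property: the boundary of any essential surface, oriented coherently on each torus in a suitable way, represents a class in one of them. In each subspace take the classes having the fixed slopes on the unfilled tori, and project them to $\bigoplus_i H_1(T_i;\mathbb R)$. The image $\Lambda$ is isotropic. An isotropic subspace meets trivially some coordinate Lagrangian, spanned by one of $\mu_i,\lambda_i$ for each $i$. Meeting $\Lambda$ trivially is a Zariski open condition on a choice of one line in each $H_1(T_i;\mathbb R)$. So, outside the zero set of a non-zero polynomial, the span of the classes $\mu_i+k_i\lambda_i$ meets every such $\Lambda$ trivially.

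Now isotope the given surface to meet the cores of the filling minimally. Its intersection with $W$ is essential, so by the above it has no boundary on any $T_i$.
\end{proof}

We now construct the links. An \textit{ordering} of a fold problem is a numbering of the $3k$ expressions $c_i-r_i$, $c_i$, $c_i+r_i$ by $1,\ldots,3k$, in which their respective numbers satisfy $p_i<q_i<s_i$. A solution \textit{respects} the ordering if the values of these expressions are weakly increasing. Every solution respects at least one of the finitely many orderings. The values then cut $[0,\ell]$ into consecutive intervals, whose lengths $w_0,\ldots,w_{3k}$ determine $\ell$, $c_i$ and $r_i$ linearly.

Fix an ordered fold problem. In $S^2\times\mathbb R\subset S^3$ take the spheres $S_j=S^2\times\{j\}$, for $0\leq j\leq 3k$. Choose disjoint disks $D_1,\ldots,D_k\subset S^2$, and put
\[
X=\bigcup_j S_j\ \cup\ \bigcup_i\partial D_i\times[p_i,\,s_i-1].
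\]
The circles $\partial D_i\times\{j\}$, $p_i\leq j<s_i$, cut $X$ into \textit{pages}. These are the disks $D_i\times\{j\}$, the annuli $\partial D_i\times[j,j+1]$, and the remaining part of each $S_j$, which we call its \textit{main page}.

Give each page $e$ a variable weight $w_e$, with $w_j$ the weight of the main page of $S_j$, and set $\chi(w)=\sum_e\chi(e)w_e$. Consider the following homogeneous equations.
\begin{itemize}
\item[(E1)] Each disk $D_i\times\{j\}$ has weight $0$.
\item[(E2)] The annulus $\partial D_i\times[j,j+1]$ has weight $w_{p_i}+\cdots+w_j$ if $j\leq q_i-1$, and weight $w_{j+1}+\cdots+w_{s_i-1}$ if $j\geq q_i-1$.
\item[(E3)] The equations of the fold problem hold, with each constant term multiplied by $\chi(w)/2$.
\end{itemize}
Write them as $f_1(w)=\cdots=f_m(w)=0$ with integer coefficients, and let $f_0=0$. Choose an integer $M$ so large that all the forms $g_i=f_i+M\sum_e w_e$ have positive coefficients. The equations say that $g_0(w)=\cdots=g_m(w)$.

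Let $P$ be the number of pages. For each $i=0,\ldots,m$ take $2P$ knots that miss the circles and cross each page $e$ transversely, twice as many times as the coefficient of $w_e$ in $g_i$. Such knots exist because the graph dual to the pages, with these even multiplicities, has an Euler circuit. Take all the knots disjoint, and denote their union by $L$. Then
\[
Y=N(X\cup L)-\operatorname{int} N(L)
\]
is a book, where $N(L)$ is taken thin. Its products are the thickened pages, punctured by $L$. It has a solid torus binding for each circle, and a binding $T^2\times[0,1]$ for each component of $L$, on which the gluing annuli are meridional.

Glue a handlebody $Z$ to each boundary component of $N(X\cup L)$. We call the image of $L$ an \textit{admissible link} for the ordered fold problem if the resulting manifold is $S^3$, the image of $L$ is hyperbolic, and $\partial Z-\gamma$ is incompressible in $Z$ for every $Z$.

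\begin{prop}\label{prop:rigid}
There is an admissible link such that every connected meridional essential surface in its exterior is isotopic into $Y$.
\end{prop}
\begin{proof}
Let $G$ be a component of the exterior of $N(X\cup L)$ in $S^3$. Its complement $H$ is a handlebody. Indeed, $H$ is a connected union of one or two balls with 1-handles, the latter being neighborhoods of arcs of $L$ and possibly cylinders $D_i\times[j,j+1]$. The many arcs of $L$ ensure that its genus is at least $5$.

Replace $G$ by the handlebody $Z$ of Proposition \ref{prop:small}, glued by a homeomorphism $H\to Z^*$. The result is again $S^3$. Some homeomorphism of $H$ is pseudo-Anosov on $\partial H$ \cite{FL}. Composing with a high power of it, we can assume that no curve of $\PP$ can be isotoped off $\gamma$. We can make these replacements for all $G$ in turn. In fact, every component other than $G$ lies in one of the balls or cylinders forming $H$, and a replacement that returns $S^3$ turns a ball containing it into a ball.

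By Lemma \ref{lem:hyp}, the exterior $W$ of $L$ and all the curves $\PP$ is hyperbolic. For each curve of $\PP$ let $\mu_i$ be its meridian and $\lambda_i$ its surface slope. The filling $W(k)$ changes the gluings by Dehn twists along meridians of the handlebodies $H$, so it is the exterior of $L$ in a 3-sphere. By Thurston's Dehn filling theorem it is hyperbolic when all $|k_i|$ are large.

To check the last admissibility condition, fix $Z$. The manifold $\partial Z\times I-\operatorname{int}N(\gamma\times\{\frac12\})$ is a book. Glue $(Z,\PP)$ and its mirror image to the two sides and apply Lemma \ref{lem:hyp}. For large $|k_i|$ the symmetric filling is hyperbolic, and it is the exterior of $\gamma$ in the double of the reglued $Z$. A compressing disk for $\partial Z-\gamma$ would double to an essential sphere. Hence the link is admissible when all $|k_i|$ are large.

Choose such a $k$ that also satisfies Lemma \ref{lem:hatcher}, with the meridians of $L$ as fixed slopes. Let $F$ be a connected meridional essential surface in $W(k)$. We can isotope $F$ into $W$ and remove its trivial intersections with the pants. Then $F$ meets the surfaces $\partial Z$ only in curves parallel to curves of $\PP$. These are essential in $F$, since the pants are incompressible on both sides. So the components of each $F\cap Z$ are $\PP$-surfaces.

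Among such positions of $F$ in $W(k)$, take one in which the intersection curves represent as many isotopy classes of curves in $F$ as possible. Suppose a component of $F\cap Z$ has an accidental annulus. We can assume that the annulus meets the other components in core circles. Pushing $F$ along it and across $\partial Z$ keeps all the old classes and adds a new one, a contradiction. So, by Proposition \ref{prop:small}, all components of $F\cap Z$ are boundary parallel. Pushing them out of $Z$, outermost first, moves $F$ into $Y$.
\end{proof}

\section{Balanced decompositions from tree solutions}\label{sec:surfaces}

We keep the ordered fold problem and the book $Y$ of Section \ref{sec:links}. The \textit{weights} $w_e$ of a standard surface $F$ are its numbers of sheets over the pages. We denote by $\widehat F$ the closed surface obtained by capping off $F$ with meridian disks of $L$. If $F$ has no tubes, then $\chi(\widehat F)=\chi(w)$.

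\begin{lem}\label{lem:graph}
Natural weights satisfying (E1) and (E2) determine a system of folds respecting the ordering, and a unique standard surface $F$ without tubes. The surface $\widehat F$ is a sphere if and only if the graph of the system is a tree.
\end{lem}
\begin{proof}
Put $\ell=\sum_j w_j$ and $c_i=w_0+\cdots+w_{q_i-1}$, and let $r_i$ be the common value of the two sums in (E2) for $j=q_i-1$.

In a solid torus binding, the annuli of $F$ correspond to disjoint arcs in a meridian disk, each joining different gluing annuli. By (E1) and (E2), at most three of the adjacent weights are non-zero, and one is the sum of the others. So the arcs exist and are determined by the weights.

Number the sheets over the main pages $1,\ldots,\ell$ in order of height. Along the cylinder $\partial D_i\times[p_i,s_i-1]$, the arcs just described carry the $r_i$ sheets over $S_{p_i},\ldots,S_{q_i-1}$ upwards to the $r_i$ sheets over $S_{q_i},\ldots,S_{s_i-1}$. The resulting annuli are disjoint, hence nested. So they join sheet $c_i+1-j$ to sheet $c_i+j$, for $1\leq j\leq r_i$. Thus $\widehat F$ consists of a sphere with holes for each vertex of the graph and an annulus for each edge, and the statement follows.
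\end{proof}

\begin{prop}\label{prop:yes}
If the fold problem has a tree solution respecting the ordering, then every admissible link has a balanced essential tangle decomposition.
\end{prop}
\begin{proof}
The solution gives $w_0,\ldots,w_{3k}$, and (E1) and (E2) give the other weights. Let $F$ be the surface of Lemma \ref{lem:graph}. Then $\widehat F$ is a sphere, so $\chi(w)=2$ and (E3) holds. A component of $L$ associated with $g_i$ meets $\widehat F$ in $2g_i(w)=2g_0(w)>0$ points.

It remains to show that $F$ is incompressible. Push the free boundary into $Y$ and surger it along the annuli joining $\gamma$ to the cusps. This gives a standard surface $Q$ without tubes, disjoint from $F$, that separates $F$ from the handlebodies $Z$. It is incompressible towards the handlebodies by admissibility, and on the other side by Lemma \ref{lem:book}(i). So a compressing disk for $F$ could be chosen disjoint from $Q$, and hence in $Y$. This contradicts Lemma \ref{lem:book}(i).
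\end{proof}

\begin{prop}\label{prop:no}
If the link of Proposition \ref{prop:rigid} has a balanced essential tangle decomposition, then the fold problem has a tree solution.
\end{prop}
\begin{proof}
By Proposition \ref{prop:rigid} and Lemma \ref{lem:book}(ii), the decomposition is given by a connected planar standard surface $F\subset Y$. Let $w$ be its weights, and suppose $\widehat F$ meets each component of $L$ in $2n$ points. If a component associated with $g_i$ carries $t$ tubes, then
\begin{equation}\label{eq:tubes}
n=g_i(w)-t .
\end{equation}

Call a sheet \textit{extreme} if it is the first or the last one over its page. There are at most $2P$ extreme sheets. Each tube is parallel to an annulus in the torus $T^2\times\{0\}$ of its binding. On each component of $L$ that carries tubes, choose a tube for which this annulus is innermost. The annulus is not contained in a gluing annulus, so both ends of the tube lie on extreme sheets.

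The graph whose vertices are the extreme sheets and whose edges are the chosen tubes has no cycle, since a cycle would give a non-separating curve in the planar surface $F$. So fewer than $2P$ components of $L$ carry tubes. Hence, for each $i$, one of the $2P$ components associated with $g_i$ has no tubes, and $g_i(w)=n$. By \eqref{eq:tubes}, $F$ has no tubes at all.

Therefore (E1), (E2) and (E3) hold, and $\chi(w)=\chi(\widehat F)=2$. By Lemma \ref{lem:graph}, the weights define a tree solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Given an ordered fold problem, we can effectively list diagrams of all its admissible links. To do so, triangulate $(N(X\cup L),L)$ and list all the ways of gluing triangulated handlebodies to its subdivisions. Recognizing $S^3$, deciding whether a link exterior is irreducible and atoroidal, and testing incompressibility are all algorithmic by normal surface theory (see \cite{La}). A diagram of each admissible link is then found by exhaustive search.

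Suppose there is an algorithm as in (a). Given a Diophantine equation, form the fold problem of Proposition \ref{prop:folds} and run two searches in parallel. The first looks for a solution of the equation in natural numbers. The second looks, for each of the finitely many orderings, for an admissible link with no balanced essential tangle decomposition, and stops when it has found one for every ordering.

If the equation is solvable, the first search stops and, by Proposition \ref{prop:yes}, the second does not. If it is not solvable, the second search stops, by Propositions \ref{prop:rigid} and \ref{prop:no}. This decides Hilbert's tenth problem, contradicting the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Ma}. So (a) holds.

If (b) failed for some $f$, we could list the essential surfaces with Euler characteristic at least $2-2f(c)$ in the exterior of the given link \cite[Theorem 6.12]{La}, and check whether one of them is meridional, planar and balanced. This contradicts (a).
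\end{proof}

\section{Appendix}

Here we prove Proposition \ref{prop:small}. The construction, and the idea of moving surfaces across its blocks, are Agol's \cite{Ag}. We apply them to surfaces that may have boundary on the two ends of a product.

Let $n=g+1$ and let $\Sigma$ be a sphere with $n$ holes along a great circle. Number the gaps between the holes by $\mathbb Z/n$. For $2\leq j-i\leq n-2$, let $\beta_{ij}$ be the loop meeting the great circle only in the gaps $i$ and $j$. For fixed $i$ these loops form a pants decomposition $P_i$. We pass from $P_i$ to $P_{i+1}$ by replacing $\beta_{ij}$ with $\beta_{i+1,j+1}$, in order of increasing $j$. This gives a closed path of elementary moves from $P_0$ to $P_n=P_0$. In $\Sigma\times S^1$, drill a level curve $B_{ij}$ for each loop introduced along the path, and call the result $V$.

The level pants of the path cut $V$ into \textit{blocks}, one for each move, each bounded by four pants. We use the following facts from \cite[Lemma 2.3, its proof, and the proof of Theorem 3.1]{Ag}.
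\begin{itemize}
\item[(A1)] The manifold $V$ is hyperbolic. Any essential surface in $V$ with level boundary slopes becomes a union of copies of the level pants after surgery along annuli joining it to level curves on $\partial V$.
\item[(A2)] In a block, the four-holed sphere obtained by joining two of the pants along their common curve is isotopic to the one obtained from the other two.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{prop:small}]
Fill the curves $B_{ij}$ with $0<i<n$ along slopes at distance one from the level slope. Choose the slopes as in Lemma \ref{lem:hatcher}, fixing the level slope on the other tori, and call the result $V'$. These fillings only insert Dehn twists in the levels. So cutting $V'$ along the pants of $P_0$ gives a handlebody $Z\cong\Sigma\times[0,1]$, and $V'$ is irreducible.

Let $\PP$ consist of the pants curves at the two ends of $Z$ and the cores of $\partial\Sigma\times[0,1]$. Its pants are incompressible in $Z$. In the standard embedding $\Sigma\times[0,1]\subset S^2\times[0,1]\subset S^3$, all curves of $\PP$ are meridians of the complementary handlebody.

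Let $F$ be a $\PP$-surface that is not boundary parallel and has no accidental annulus. It is essential in $V'$. It has no accidental annulus there either: one could be cut at its first essential intersection with the pants of $P_0$, giving one in $Z$. By the annulus theorem, no essential non-peripheral curve of $F$ is homotopic in $V'$ to a level curve of $\partial V'$. By Lemma \ref{lem:hatcher}, $F$ is isotopic into $V$. By (A1), it consists of level pants joined by annuli around the filled curves $B_{ij}$.

We record this as a lattice path. Consider the points $(i,j)$ with $0\leq i\leq n$ and $1\leq j-i\leq n-1$. Those with $j-i\in\{1,n-1\}$ represent holes of $\Sigma$, and the others represent the curves $B_{ij}$. Call a point \textit{inner} if it represents a filled curve. A unit step represents a level pair of pants, with its third boundary curve on a hole, and a unit square represents a block. The two steps from $(i,i+2)$ to the adjacent hole points represent the same pair of pants, and so do the two from $(i,i+n-2)$. Thus $F$ is a closed path through inner points, or a path whose endpoints are not inner and whose other vertices are inner.

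Two consecutive steps cannot represent the same pair of pants. Indeed, the level slope is a longitude of each filling solid torus. So the fundamental group of the corresponding four-holed sphere in $F$ would map onto that of the pair of pants, and $F$ would not be $\pi_1$-injective.

For the same reason, the route of a joining annulus around a filled curve does not affect the homotopy class of $F$, up to a Dehn twist of $F$. So by (A2) we can interchange two consecutive perpendicular steps by a homotopy of $F$. The new middle vertex represents a non-peripheral curve of $F$, so it is again inner. It follows that the path has no two opposite steps, since interchanges would make some such pair consecutive. In particular the path is not closed, and its steps can be permuted freely with all intermediate vertices remaining inner.

Suppose that the path has at least two steps. Denote the four kinds of steps by $\pm\mathbf i$ and $\pm\mathbf j$.

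First assume that it starts at a hole point, with next vertex $(i,i+2)$. Its first step can be read as $+\mathbf j$ or as $-\mathbf i$, so it has no steps $-\mathbf j$ or $+\mathbf i$. It therefore ends on the line $i=0$ or at a hole point with $j-i=n-1$. In both cases its last step can be read as $-\mathbf i$. Read the first step as $+\mathbf j$, and move the last step to the front. We obtain a path of the same kind whose second vertex is $(i-1,i+1)$. This can be repeated indefinitely, which is impossible because inner points have $i>0$. The case where the next vertex is $(i,i+n-2)$ is symmetric.

So neither endpoint is a hole point. As there are no opposite steps, the path runs from the line $i=0$ to the line $i=n$, and has $n$ steps $+\mathbf i$. Putting these steps first produces an intermediate vertex with $j-i=1$, again a contradiction.

Hence the path has a single step, and neither of its ends is inner. Then $F$ is isotopic to one of the pants of $P_0$. Being disjoint from them, it is parallel to one of them \cite{Wa}. So $F$ is boundary parallel in $Z$, contrary to our assumption.
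\end{proof}

\end{document}
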